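\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{assumption}[theo]{Assumption}
\theoremstyle{remark}
\newtheorem{ex}[theo]{Example}
\def\Z{\mathbb Z}\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}
\def\A{\mathbb A}\def\T{\mathbb T}\def\cS{\mathcal S}\def\cT{\mathcal T}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Weighted quadrant walks counted by length]{The differential nature of the series counting weighted quadrant walks by length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For weighted small step walks in the quadrant, we determine when the univariate series $Q(1,1;t)$, $Q(1,0;t)$, $Q(0,1;t)$ and $Q(0,0;t)$ are holonomic and when they are differentially algebraic. For nonsingular models, each of them is holonomic if and only if the group is finite. Differential algebraicity follows the same rule as for the trivariate series, apart from exceptions that we determine completely. In particular, the series counting all walks is nonholonomic for the $56$ unweighted models with infinite group, and differentially transcendental for exactly $47$ of them. The proofs rest on an expansion at the critical value of $t$, in which small divisors appear.
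\end{abstract}
\maketitle

\section*{Introduction}

Give each step $(i,j)\in\{0,\pm1\}^2$ a weight $d_{i,j}\geq0$, and each walk the product of the weights of its steps. Let $q_{i,j,k}$ be the total weight of the walks of length $k$ from $(0,0)$ to $(i,j)$ that stay in $\Z_{\geq0}^2$. Put
\begin{gather*}
Q(x,y;t)=\sum q_{i,j,k}\,x^iy^jt^k,\\
S(x,y)=\sum d_{i,j}x^iy^j=\frac{A_{-1}(x)}y+A_0(x)+A_1(x)y=\frac{B_{-1}(y)}x+B_0(y)+B_1(y)x .
\end{gather*}
We study the series $t\mapsto Q(\alpha,\beta;t)$ for fixed $\alpha,\beta\geq0$. Such a series is \emph{holonomic} (resp.\ \emph{D-algebraic}) if it satisfies a nontrivial linear (resp.\ algebraic) differential equation over $\C(t)$. It is \emph{D-transcendental} if it is not D-algebraic.

A model is \emph{nonsingular} if its steps lie in no closed half-plane through the origin. We call it \emph{singular} if
\[
d_{-1,0}=d_{-1,-1}=d_{0,-1}=0,\qquad d_{1,-1}d_{-1,1}>0,\qquad d_{1,0}+d_{0,1}+d_{1,1}>0 .
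\]
The remaining models are trivial or reduce to half-plane problems, and their series are algebraic \cite{BMM}. The \emph{group} of the walk is generated by
\[
\iota_1(x,y)=\Bigl(x,\frac{A_{-1}(x)}{A_1(x)y}\Bigr),\qquad \iota_2(x,y)=\Bigl(\frac{B_{-1}(y)}{B_1(y)x},y\Bigr).
\]
A rational function \emph{decouples} if, on the curve $tS(x,y)=1$, it equals $f_1(x)+f_2(y)$ with $f_1,f_2$ rational over $\C(t)$.

\subsection*{Why univariate series}
The series $Q(1,1;t)$ counts all walks, $Q(1,0;t)$ those ending on an axis, and $Q(0,0;t)$ the excursions. Differential equations for $Q(x,y;t)$ pass to these specializations. Transcendence statements do not, and we shall see that they can really fail to.

\subsection*{Literature}
Dreyfus and Raschel \cite{DR} continued the weighted series to the universal cover of the kernel curve. Following \cite{DHRS}, they deduced sufficient conditions for D-transcendence in $x$ and $y$, at fixed $t$. The trivariate problem has since been settled. For a nonsingular model, $Q(x,y;t)$ is holonomic if and only if the group is finite \cite{DER} (see also \cite{Har}). If the group is infinite, it is D-algebraic, in any of the three variables, if and only if $xy$ decouples \cite{BBMR,HS,DH,Dre}. Singular models are treated in \cite{DHRS2,DH}.

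Much less is known about specializations. For the $51$ nonsingular unweighted models with infinite group, $Q(0,0;t)$ is nonholonomic because its critical exponent is irrational \cite{BRS}. That argument does not cover all weights. For $Q(1,1;t)$, the asymptotic estimates it needs \cite{DW,Dur} come with conditions on the drift. For the five unweighted singular models, $Q(1,1;t)$ is nonholonomic \cite{MR,MM}, and its finer nature is left open in \cite{BDR}. Nonholonomy of unweighted univariate series is also the subject of recent work by Mishna, Pannier and Pulido \cite{Pul}. We have not been able to compare it in detail with Theorem~\ref{thm:holo}. We know of no earlier proof that any of these univariate series is D-transcendental.

\subsection*{Main results}

\begin{theo}\label{thm:holo}
For a nonsingular model and any $\alpha,\beta\geq0$, the series $Q(\alpha,\beta;t)$ is holonomic if and only if the group is finite.
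\end{theo}

By rescaling the weights one may take $\alpha,\beta\in\{0,1\}$. Consider three families of models:
\begin{align*}
\mathcal A:&\quad d_{1,-1}=d_{-1,1}=0\ \text{ and }\ S(x,y)=S(1/x,1/y);\\
\mathcal B:&\quad d_{1,-1}=d_{-1,1}=0\ \text{ and }\ S(x,y)=S(1/y,1/x);\\
\mathcal C:&\quad d_{1,1}=d_{-1,-1}=0,\quad S(x,y)=S(1/x,1/y)\ \text{ and }\ d_{1,-1}\in\{d_{1,0},d_{0,1}\}.
\end{align*}

\begin{theo}\label{thm:main}
Consider a nonsingular model with infinite group.
\begin{enumerate}
\item $Q(0,0;t)$ is D-algebraic if and only if $xy$ or $1/(xy)$ decouples.
\item $Q(1,1;t)$ is D-algebraic if and only if $xy$ decouples or $S\in\mathcal A\cup\mathcal B\cup\mathcal C$.
\item $Q(1,0;t)$ is D-algebraic if and only if $xy$ decouples or $S(x,\kappa y)\in\mathcal C$ for some $\kappa>0$. The statement for $Q(0,1;t)$ is symmetric.
\end{enumerate}
\end{theo}

\begin{theo}\label{thm:sing}
For a singular model, $Q(\alpha,\beta;t)$ is D-transcendental for all $\alpha,\beta\geq0$ with $(\alpha,\beta)\neq(0,0)$.
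\end{theo}

\begin{coro}\label{cor}
For the $56$ unweighted models with infinite group, the series $Q(1,1;t)$, $Q(1,0;t)$ and $Q(0,1;t)$ are nonholonomic. They are D-algebraic for the $9$ decoupled models and D-transcendental for the other $47$. Among the $51$ nonsingular ones, $Q(0,0;t)$ is D-algebraic for $14$ and D-transcendental for $37$.
\end{coro}

The exceptional families are needed. For $S=2(x+1/x)+xy+1/(xy)$, the series $Q(1,1;t)$ is D-algebraic while $Q(x,y;t)$ is not (Example~\ref{ex}). We do not address which of the holonomic specializations are algebraic.

Near the critical value $t=1$, we expand the series in powers of a function that behaves like $(1-t)^{\nu(t)/2}$, where $\nu$ is a ratio of elliptic integrals. The coefficients have denominators $\sin\pi m\nu(t)$. A nonconstant exponent rules out linear equations, and an accumulation of poles rules out algebraic ones.

Several ingredients are borrowed. Expansions at the critical point were obtained for two decoupled models in \cite{ENR}, by the Jacobi transformation. The orbit criterion for decoupling comes from \cite{DHRS,HS}, and the use of an elliptic surface from \cite{Dui,HS}. Section~\ref{sec:suff} adapts the invariant method of \cite{BBMR}; the sufficiency of decoupling was already known. The linearization in Proposition~\ref{prop:crit} goes back to Hurwitz \cite{Hur}. Section~\ref{sec:sing} uses an elementary form of an argument from \'Ecalle's alien calculus \cite{Eca}.

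\subsection*{Structure of the paper}
\begin{itemize}
\item Section~\ref{sec:kernel}: the kernel curve, decoupling, and the degeneration at the critical point.
\item Section~\ref{sec:exp}: the expansion of the series at that point.
\item Section~\ref{sec:nec}: Theorem~\ref{thm:holo}, and necessity in Theorem~\ref{thm:main}.
\item Section~\ref{sec:suff}: sufficiency in Theorem~\ref{thm:main}.
\item Section~\ref{sec:sing}: Theorem~\ref{thm:sing} and Corollary~\ref{cor}.
\end{itemize}

\section{The kernel curve}\label{sec:kernel}

\subsection{Functional equation}
Let $K=xy(1-tS)$. By \cite[Lemma~1]{DR},
\begin{equation}\label{eq:fe}
K(x,y)Q(x,y)=xy-R_x-R_y,
\end{equation}
where $R_x=-K(x,0)Q(x,0)$ and $R_y=K(0,0)Q(0,0)-K(0,y)Q(0,y)$.

If a nonsingular model has a finite group, then $Q$ is holonomic in all three variables \cite[Theorem~2]{DER}, and so are its specializations \cite{Lip}. \emph{Until Section~\ref{sec:sing}, the model is nonsingular and the group is infinite.}

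The closure $E$ of $\{K=0\}$ in $\mathbb P^1\times\mathbb P^1$ is then a smooth curve of genus one over $\C(t)$, and $\iota_2\iota_1$ is a translation of infinite order. Points of $E$ have coordinates algebraic over $\C(t)$, and \emph{rational} means defined over $\C(t)$. The zeros and poles of $x$ and $y$ have constant coordinates, so they are rational. Let $d\omega$ be a holomorphic differential. It is proportional to $dx/\partial_yK$, and both involutions change its sign.

\subsection{Decoupling}
An \emph{invariant family} $g$ consists of a regular formal germ at each point of $E$, such that $g\circ\iota_1=g\circ\iota_2=g$. For a rational function $f$, put $L_f(g)=\sum\Res fg\,d\omega$.

\begin{lemma}\label{lem:dec}
The function $f$ decouples if and only if $L_f(g)=0$ for every invariant family $g$.
\end{lemma}
\begin{proof}
The form $f_1(x)g\,d\omega$ is odd under $\iota_1$, so its residues cancel. The same holds for $f_2(y)g\,d\omega$.

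Conversely, an orbit is an infinite chain whose consecutive points are exchanged by $\iota_1$ or $\iota_2$. It has at most one end, which is fixed by one involution. Subtracting a function of $x$ or of $y$ moves a principal part to a neighbouring point. So we may assume that $f$ has at most one pole in each orbit. If the orbit has an end, we may also assume that the pole is there and has an odd principal part. Every germ at that pole (every even germ, at an end) extends to an invariant family that vanishes on the other orbits. Hence $f$ has no pole and is constant. Taking traces gives a decoupling over $\C(t)$.
\end{proof}

The model has \emph{type} I if $d_{1,1}\neq0$, type II if $d_{1,1}=0$ and $d_{1,0}d_{0,1}\neq0$, and type III otherwise. Let $P_1$ be a pole of $x$ and $P_2$ a pole of $y$, with $P_1=P_2=(\infty,\infty)$ when $d_{1,1}=0$.

\begin{lemma}\label{lem:res}
There is $c\neq0$ with the following property. If $g$ is regular and $\iota_1$-invariant near the poles of $x$, and regular and $\iota_2$-invariant near the poles of $y$, then
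\[
L_{xy}(g)=c\,\bigl(g(P_1)-g(P_2)\bigr),\qquad c\,g'(P_1),\qquad c\,g''(P_1)
\]
in types {\rm I}, {\rm II}, {\rm III} respectively.
\end{lemma}
\begin{proof}
The residue theorem gives $L_{xy}(1)=0$. In type I, $x$ and $y$ have no common pole. The trace of $xy\,d\omega$ to the $x$-line is proportional to $dx/A_1(x)$, which has a simple pole at infinity. So the poles of $x$ contribute $c\,g(P_1)$ with $c\neq0$. Similarly those of $y$ contribute $c'g(P_2)$, and $c'=-c$.

In the other types, replace $g$ by $g-g(P_1)$. The poles of $xy$ other than $P_1$ are simple and lie among $\iota_1P_1,\iota_2P_1$, so they no longer contribute. In type II the pole $P_1$ is double. In type III it is triple and fixed by an involution, so that $g$ is even there.
\end{proof}

Thus $xy$ decouples in type I exactly when $P_1$ and $P_2$ lie in one orbit, in type II exactly when $P_1$ has a nontrivial stabilizer, and never in type III.

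\begin{lemma}\label{lem:corners}
If the four weights $d_{\pm1,\pm1}$ are nonzero, no zero or pole of $x$ lies in the orbit of a zero or pole of $y$. In particular neither $xy$ nor $1/(xy)$ decouples.
\end{lemma}
\begin{proof}
At a rational point, exactly one of $x,y$ has a finite nonzero limit as $t\to0$. Indeed, they cannot both have one, since $S=1/t$. If neither had one, $S$ would have a pole of order at least two at $t=0$. Each involution fixes a coordinate, so it preserves which coordinate has such a limit. The last assertion follows, using for $1/(xy)$ the reversed model $S(1/x,1/y)$.
\end{proof}

\subsection{Reductions}\label{sec:red}
Replacing $S$ by $cS(ux,vy)$, with $c,u,v>0$, replaces $Q$ by $Q(ux,vy;ct)$. Changing $d_{0,0}$ amounts to a homography on $t$ and a rational factor.

Call a model \emph{diagonal} if $d_{\pm1,0}=d_{0,\pm1}=0$. For such a model, with $d_{0,0}=0$, write $S(x,y)^2=\widetilde S(x^2,y^2)$. At odd times both coordinates of the walk are odd, so the next step cannot leave the quadrant. Hence
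\begin{equation}\label{eq:diag}
Q(x,y;t)=1+t\,d_{1,1}\,xy\,\bigl(1+tS(x,y)\bigr)\,\widetilde Q(x^2,y^2;t^2).
\end{equation}
The map $(x,y)\mapsto(x^2,y^2)$ intertwines the involutions of the two models, so both groups are infinite. Lemma~\ref{lem:corners} applies to both, and neither lies in $\mathcal A\cup\mathcal B\cup\mathcal C$ after any rescaling. It is therefore enough to treat $\widetilde S$, which is not diagonal. Moving the minimum of $S$ on $\R_{>0}^2$ to $(1,1)$, we arrive at the following.

\begin{assumption}
Until Section~\ref{sec:sing}, the model is not diagonal, it has zero drift, and $S(1,1)=1$. The numbers $\alpha,\beta\geq0$ are arbitrary.
\end{assumption}

\subsection{Uniformization}
We recall results of \cite[Sections~1.4 and~2]{DR}, valid for $0<t<1$. The discriminant
\[
D(x)=x^2\bigl((1-tA_0)^2-4t^2A_1A_{-1}\bigr)
\]
has four distinct roots $a_1,\dots,a_4$ in $\mathbb P^1(\R)$, in cyclic order, with $-1<a_1<a_2<1<|a_3|,|a_4|$. The curve has periods $\omega_1\in i\R_{>0}$ and $\omega_2>0$, and $\iota_2\iota_1$ is the translation by some $\omega_3\in(0,\omega_2)$.

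We shift the variable $\omega$ of \cite{DR} by $\omega_2/2$ and multiply it by $2\pi/\omega_3$. The periods become $i\lambda$ and $2\pi\nu$, where $\lambda>0$ and $\nu=\omega_2/\omega_3>1$. The results of \cite{DR} then read as follows, with $\Sigma=\{0<\re\omega<\pi\}$.
\begin{itemize}
\item The involutions are $\iota_1(\omega)=-\omega$ and $\iota_2(\omega)=2\pi-\omega$.
\item The function $x$ maps the boundary of the rectangle with vertices $0$, $i\lambda/2$, $i\lambda/2+\pi\nu$, $\pi\nu$ bijectively to $\mathbb P^1(\R)$, and these vertices to $a_1,\dots,a_4$. The real points of the curve form the lines $\im\omega\in\frac\lambda2\Z$.
\item The component of $\{|x|<1\}$ containing $i\R$ and the component of $\{|y|<1\}$ containing $\pi+i\R$ cover $\overline\Sigma$. From these components, $R_x$ and $R_y$ extend to $i\lambda$-periodic meromorphic functions on $\C$, and
\begin{equation}\label{eq:RR}
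R_x+R_y=xy,\qquad R_x(-\omega)=R_x(\omega),\qquad R_y(2\pi-\omega)=R_y(\omega).
\end{equation}
\end{itemize}
The continuation is obtained by iterating \eqref{eq:RR}, so $R_x$ and $R_y$ are meromorphic in $(\omega,t)$ near $\C\times(0,1)$.

We use the same letter for a point of $E$ and a lift of it, which is a function of $t$. We write $\equiv$ for congruence of such functions modulo $i\lambda\Z+2\pi\nu\Z+2\pi\Z$. Two points $z,z'$ lie in one orbit exactly when $z\equiv\pm z'$. We say that $z$ is \emph{torsion} if $nz\equiv0$ for some $n\geq1$. Put
\[
\cS=\{P_1+P_2,\,P_1-P_2\},\qquad\{2P_1\},\qquad\varnothing
\]
in types I, II, III respectively. Then $xy$ decouples if and only if $0\in\cS$, membership being understood modulo $\equiv$.

\begin{lemma}\label{lem:strip}
Let $\mu=\min(\pi,\pi\nu-\pi)$. Modulo the periods, the zeros of $x$ satisfy $|\re\omega|\leq\mu$ and those of $y$ satisfy $|\re\omega-\pi|\leq\mu$. The same holds for the poles after a translation by $\pi\nu$.
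\end{lemma}
\begin{proof}
By convexity in logarithmic coordinates, $\{S=1/t\}\cap\R_{>0}^2$ is an oval around $(1,1)$. It must be the line $\im\omega=\lambda/2$, and $0<a_2<1<a_3<\infty$.

The real points $\pi$ and $\pi+\pi\nu$ are fixed by $\iota_2$. Suppose that $0<x<\infty$ at one of them. Then $y<0$, since the point is not on the oval and $A_{\pm1}$ have no positive root. There $xB_1(y)=B_{-1}(y)/x=:u$ and $1/t=B_0(y)+2u\leq d_{0,0}+2u$. So $u>0$ and $u^2=B_1(y)B_{-1}(y)\leq d_{1,0}d_{-1,0}$. This gives $1/t\leq1$, a contradiction.

The part of $[0,\pi\nu]$ where $x\in[-\infty,0]$ is therefore an interval containing $\pi$ and $\pi\nu-\pi$. On the rectangle, the zero of $x$ is the left end of this interval or lies on $i\R$. The pole is its right end or lies on $\pi\nu+i\R$. The argument for $y$ is symmetric.
\end{proof}

In particular $xy$ is holomorphic on $\Sigma$. By \eqref{eq:RR}, $R_x$ is holomorphic for $|\re\omega|<\pi$ and $R_y$ for $0<\re\omega<2\pi$. We choose zeros $Z_1$ of $x$ and $Z_2$ of $y$ in $\overline\Sigma$, and poles $P_j=\pi\nu+P_j'$ with $P'_j\in\overline\Sigma$. Since $\pi+2\mu<2\pi\nu$, we can take $Z_1=Z_2$ if $d_{-1,-1}=0$, and $P_1=P_2$ if $d_{1,1}=0$.

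\subsection{The critical point}
Let $\A$ be the field of convergent Puiseux series in $1-t$, seen as germs at $t=1^-$. Put $q=e^{-\lambda/\nu}$.

\begin{lemma}\label{lem:critical}
\begin{enumerate}
\item $q\in\A$, and $q\to0$ as $t\to1$.
\item $\nu$ is a bounded, nonconstant element of $\A$.
\item Let $z$ be a point at which $x$ or $y$ takes a constant value $\gamma$. Modulo $i\lambda$, any lift of $z$ is a bounded element of $\A$ if $\gamma\neq1$. It is $i\lambda/2$ plus such an element if $\gamma=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The minimum of $S$ at $(1,1)$ is nondegenerate. So $1$ is exactly a double root of $D$ at $t=1$, and $a_2,a_3=1\mp c\sqrt{1-t}+O(1-t)$ with $c>0$. The limits of $a_1$ and $a_4$ are the other two roots, and can only coincide at $-1$. But $D(-1)=0$ at $t=1$ forces $A_1(-1)A_{-1}(-1)>0$ and equality in
\[
2\sqrt{A_1(-1)A_{-1}(-1)}\leq A_1(1)+A_{-1}(1)=1-A_0(1)\leq1-A_0(-1),
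\]
which makes the model diagonal. So the limits of $a_1,a_4$ are simple roots.

Now $q^{1/2}$ is the Jacobi nome attached to the cross-ratio $\frac{(a_3-a_2)(a_4-a_1)}{(a_3-a_1)(a_4-a_2)}$, which is algebraic and tends to $0$. This proves (1).

An integral of $dx/\sqrt D$ between algebraic endpoints, along a path that stays away from $1$, is a bounded element of $\A$. At $t=1$, the only point of the curve with $x=1$ or $y=1$ is $(1,1)$. So this applies to $\omega_2$, to the points with $\gamma\neq1$, and to $\omega_3$, which comes from a real fixed point of $\iota_2$ off the oval. Moreover $\omega_3$ does not tend to $0$. Otherwise the point above $a_1$ would become fixed by both involutions, hence singular, and $a_1$ would become a multiple root. For $\gamma=1$, substitute $x=a_2+(a_3-a_2)u$ in $\int_{a_2}^1dx/\sqrt D$. This proves (3) and the first part of (2).

Suppose that $\nu$ is constant. It is irrational, as the group is infinite. Continuation along a loop in $t$ changes both $\omega_2$ and $\omega_3=\omega_2/\nu$ by periods, so it fixes $\omega_2$. Then $q=e^{2\pi i\omega_1/\omega_2}$ is single-valued and bounded on a punctured sphere. Hence it is constant, contradicting (1).
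\end{proof}

From now on $Z_j$ and $P_j$ denote bounded lifts. We use $q$ as local variable; this does not change $\A$.

\section{Expansion of the series at the critical point}\label{sec:exp}

\subsection{Continuation in $t$}
For small $t$, the series $R_x$ and $R_y$ converge on discs containing $\alpha$ and $\beta$. So there are lifts $z_1,z_2$ with $x(z_1)=\alpha$ and $y(z_2)=\beta$ such that
\[
F:=R_x(z_1)+R_y(z_2)=\alpha\beta-K(\alpha,\beta)\,Q(\alpha,\beta;t).
\]
Here $z_1=Z_1$ if $\alpha=0$, and $z_2=Z_2$ if $\beta=0$.

The factor $K(\alpha,\beta)$ is nonzero except in the \emph{degenerate case} $\alpha=\beta=d_{-1,-1}=0$. In that case $K(x,0)$ vanishes at $Z_1$ to order $j=1$ if $d_{-1,0}d_{0,-1}\neq0$, and to order $j=2$ otherwise. We then put $F=R_x^{(j)}(Z_1)$, which is $Q(0,0;t)$ times a factor that continues to a nonzero element of $\A$.

We continue $F$ to $t=1^-$ along a path close to $(0,1)$ that avoids the branch points of $z_1,z_2$. If $Q(\alpha,\beta;t)$ is holonomic or D-algebraic, the resulting germ has the same property over $\A$. By Lemma~\ref{lem:critical}, modulo $i\lambda$ we have
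\[
z_1=w_1\quad\text{if }\alpha\neq1,\qquad z_1=w_1+i\lambda/2\quad\text{if }\alpha=1,
\]
with $w_1\in\A$ bounded. Put $e_1=2$ in the first case and $e_1=1$ in the second. Define $w_2,e_2$ from $\beta$ in the same way.

\subsection{A ring of expansions}
Put $\ell=\log q$ and $Y=q^{\nu/2}=e^{-\lambda/2}$. Let $\mathcal R$ be the differential ring of formal series $\sum_{N\geq0}C_NY^N$ with $C_N\in\C((q^{1/r}))[\ell]$, where $r$, the order of the pole and the degree in $\ell$ are bounded independently of $N$.

Write $\nu/2=\eta_0+\eta$, with $\eta_0>0$ constant and $\eta\to0$. Then $\eta\neq0$. Expanding $Y^N=q^{N\eta_0}e^{N\eta\ell}$ turns an element $\widehat F$ of $\mathcal R$ into a series in monomials $q^a\ell^k$. We write $F\sim\widehat F$ if this series is the asymptotic expansion of $F$ as $q\downarrow0$ and can be differentiated term by term.

\begin{lemma}\label{lem:inj}
If $0\sim\widehat F$, then $\widehat F=0$. Consequently, if $F\sim\widehat F$, every differential equation over $\A$ satisfied by $F$ is satisfied by $\widehat F$.
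\end{lemma}
\begin{proof}
Substitute $\ell=u/\eta$ in the vanishing series. We get $\sum_Nq^{N\eta_0}C_N(q,u/\eta)e^{Nu}=0$ as a power series in $u$. The $q$-valuations of the summands tend to infinity. If $\widehat F\neq0$, the least power of $q$ occurring in any summand has as coefficient a finite sum $\sum p_N(u)e^{Nu}$, with polynomials $p_N$ not all zero. Such a sum is nonzero.
\end{proof}

\subsection{The expansion}
With $c\in\A\setminus\{0\}$ from Lemma~\ref{lem:res}, put, according to the type,
\begin{equation}\label{eq:sm}
s_m=c\,(\cos mP_1'-\cos mP_2'),\qquad -c\,m\sin mP_1',\qquad -c\,m^2\cos mP_1'.
\end{equation}

\begin{theo}\label{thm:exp}
There is a formal Puiseux series $C_0$ such that
\begin{equation}\label{eq:exp}
F\sim\sum_{N\geq0}C_NY^N=C_0+\sum_{m\geq1}\frac{2s_m}{\sin\pi m\nu}\cdot\frac{Y^{e_2m}\cos mw_2-Y^{e_1m}\cos mw_1}{1-Y^{2m}} .
\end{equation}
In the degenerate case, the last numerator is replaced by $-Y^{2m}\,\partial_w^j\cos mw|_{w=Z_1}$.
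\end{theo}

Each $C_N$ with $N\geq1$ is a finite sum. It is meromorphic in $q^{1/r}$ on a disc that does not depend on $N$.

\begin{proof}
\emph{Removing the imaginary period.} By Lemma~\ref{lem:strip}, the bounded poles of $xy$ with $\pi/2<\re\omega<\pi/2+2\pi\nu$ are among
\[
\pi\nu\pm P_1',\qquad \pi\nu+P_2',\qquad \pi\nu+2\pi-P_2',
\]
and have real part in $[\pi,2\pi\nu]$. All sums of residues below run over these poles. Let $\varphi$ be the $2\pi\nu$-periodic combination of cotangents and their derivatives that has the same principal parts there. The residues sum to zero, so $\varphi$ decays exponentially as $\im\omega\to\pm\infty$. By Liouville's theorem,
\[
xy=f_0+\sum_{k\in\Z}\varphi(\omega+ik\lambda),
\]
with $f_0$ independent of $\omega$. The function $\varphi$ is rational in $e^{i\omega/\nu}$ with coefficients in $\A$, and a shift by $i\lambda$ multiplies $e^{i\omega/\nu}$ by $q$. Evaluating at a point where $x=2$ shows that $f_0\in\A$.

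\emph{Splitting $\varphi$.} On $\Sigma$, Fourier inversion gives $\varphi(\omega)=\int_\R\widehat\varphi(\xi)e^{\xi\omega}d\xi$. Shifting by $2\pi\nu$ the line of integration that defines $\widehat\varphi$, we find
\[
\widehat\varphi(\xi)=-\frac{\sum\Res\,xy\,e^{-\xi(\omega-\pi\nu)}d\omega}{2\sinh\pi\nu\xi}.
\]
Let $n(\xi)=\sum\Res\,xy\cosh\xi(\omega-\pi\nu)\,d\omega$. This function is even and vanishes at $0$. By Lemma~\ref{lem:res}, $n(im)=s_m$. Define
\begin{equation}\label{eq:V}
V(\omega)=\int_\R\frac{n(\xi)\,e^{\xi(\omega-\pi)}}{2\sinh\pi\nu\xi\,\sinh\pi\xi}\,d\xi,\qquad U=\varphi-V.
\end{equation}
Then $V$ is holomorphic for $0<\re\omega<2\pi$, and $V(2\pi-\omega)=V(\omega)$. Both $\widehat\varphi(\xi)-\widehat\varphi(-\xi)$ and $\widehat V(\xi)-\widehat V(-\xi)$ equal $-n(\xi)/\sinh\pi\nu\xi$. So $\widehat U$ is even, and $U$ is even and holomorphic for $|\re\omega|<\pi$. These relations continue $U$ and $V$ meromorphically to $\C$.

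The function
\[
R_y-\sum_kV(\omega+ik\lambda)=f_0+\sum_kU(\omega+ik\lambda)-R_x
\]
is $i\lambda$-periodic, invariant under both involutions, and holomorphic on $\overline\Sigma$. So it is constant, and
\begin{equation}\label{eq:Fsum}
F=f_0+\sum_{k\in\Z}\bigl(U(z_1+ik\lambda)+V(z_2+ik\lambda)\bigr).
\end{equation}

\emph{Asymptotics.} After multiplication by a fixed power $q^\kappa$, the integrand in \eqref{eq:V} is holomorphic in $q^{1/r}$ near $0$, and so is $\widehat U$. Hence $U$ and $V$ are meromorphic in $(\omega,q^{1/r})$ near $\C\times\{0\}$. The terms of \eqref{eq:Fsum} with bounded argument therefore lie in $\A$.

Move the contour in \eqref{eq:V} to a line $\im\xi=A$ that is free of poles at $q=0$. It crosses the poles $im$ and $im/\nu$, which are distinct for small $q\neq0$ since $\nu$ is nonconstant. As $\im\omega\to+\infty$ we obtain
\begin{equation}\label{eq:Vas}
V(\omega)=\sum_{0<m<A}\frac{s_m\,e^{im\omega}}{\sin\pi m\nu}+\sum_{0<m<A\nu(0)}v_m\,e^{im\omega/\nu}+O\bigl(q^{-\kappa}e^{-A\im\omega}\bigr).
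\end{equation}
All coefficients lie in $\A$, and their pole orders are at most $\kappa$ plus the order of $\eta$. The remainder is uniform for complex $q^{1/r}$ near $0$, so Cauchy's estimates control its derivatives. The same argument applies to $U$, with $-s_m$ in place of $s_m$ and other coefficients $v_m$. The symmetries and the relation $U+V=\varphi$ extend these expansions to every vertical strip.

Insert them in \eqref{eq:Fsum}, using the symmetries for the terms with negative imaginary part. The second sum in \eqref{eq:Vas} only contributes to $C_0$. The first one contributes
\[
\frac{2s_m\cos mw_2}{\sin\pi m\nu}\sum_{k\geq0}Y^{(e_2+2k)m},
\]
and similarly for $U$. This gives \eqref{eq:exp}. In the degenerate case, differentiate $\sum_kU(\omega+ik\lambda)$ before evaluating it.
\end{proof}

\section{Nonholonomy and differential transcendence}\label{sec:nec}

\subsection{Two criteria}

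\begin{propo}\label{prop:crit}
Let $F\sim\sum C_NY^N$ be as in Theorem~\ref{thm:exp}.
\begin{enumerate}
\item If $F$ is holonomic over $\A$, then $C_N=0$ for all $N\geq1$.
\item If $F$ is D-algebraic over $\A$, then for small $q_0$ the poles of all the $C_N$, $N\geq1$, have no accumulation point in $I=(0,q_0)$.
\end{enumerate}
\end{propo}
\begin{proof}
(1) By Lemma~\ref{lem:inj}, an operator $\sum_{k\leq n}c_k\partial_q^k$ with $c_n\neq0$ that kills $F$ kills each $C_NY^N$. The coefficient of $\ell^nY^N$ in the result is $c_nC_N(N\nu'/2)^n$, and $\nu'\neq0$.

(2) The formal series satisfies the equation of $F$. So does $C_0$, as one sees by setting $Y=0$. Hence their difference $G=\sum_{N\geq1}C_NY^N$ is D-algebraic over $\A$. Take an equation $P(G)=0$ of least order, and then of least degree, so that its linearization at $G$ is nonzero. Write this linearization as $Y^k(\mathcal L+O(Y))$, where $\mathcal L$ is a nonzero differential operator over $\A[\ell]$.

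Choose $q_0$ so that all the $C_N$ and the coefficients of $P$ are meromorphic near $I$. Let $G_{<N}$ be the sum of the terms of $G$ of degree less than $N$. For $N>k$, Taylor's formula gives
\[
Y^k\mathcal L(C_NY^N)=-P(G_{<N})+O(Y^{N+k+1}).
\]
The coefficient of $Y^{N+k}$ is an inhomogeneous linear differential equation for $C_N$. It holds on all of $I$ by analytic continuation. Its leading coefficient is that of $\mathcal L$, and its right side is a differential polynomial in $C_1,\dots,C_{N-1}$.

By induction, every pole of $C_N$ in $I$ is a pole of one of $C_1,\dots,C_k$, a pole of a coefficient of $P$ or $\mathcal L$, or a zero of the leading coefficient of $\mathcal L$. These points do not accumulate in $I$.
\end{proof}

\subsection{The lines $x=\alpha$ and $y=\beta$}
Let $\mathcal X$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ at the eight base points of the pencil $\{K=0\}$. It is a relatively minimal elliptic surface with generic fibre $E$. We use the following standard facts \cite{Dui,SS}.
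\begin{itemize}
\item Rational automorphisms of $E$ extend to automorphisms of $\mathcal X$.
\item The group $\Pic\mathcal X$ is freely generated by the classes $H_1,H_2$ of the lines $x=\text{const}$ and $y=\text{const}$, and by the eight exceptional classes.
\item The restriction $\Pic\mathcal X\to\Pic E$ is onto. Its kernel is generated by the components of fibres, which have self-intersection at least $-2$. This kernel has rank $1+\sum_t(m_t-1)$, where $m_t$ is the number of components of the fibre at $t$.
\end{itemize}

\begin{lemma}\label{lem:lines}
Let $\alpha>0$ and $\beta\geq0$.
\begin{enumerate}
\item $z_1\not\equiv\pm z_2$.
\item If $\beta>0$ and a rational automorphism $\theta$ sends $z_1$ to $z_2$, then $y\circ\theta$ is $\beta x/\alpha$ or $\alpha\beta/x$.
\item If $z_1$ or $z_1\pm Z_2$ is torsion, then $\alpha=1$ and $S(x,y)=S(1/x,1/y)$.
\item If $S(x,y)=S(1/x,1/y)$, then $(x,y)\mapsto(1/x,1/y)$ is the translation by $\pi\nu$. Modulo the periods, $2z_1=\pi\nu$ if $\alpha=1$, and $2z_2=2\pi+\pi\nu$ if $\beta=1$.
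\end{enumerate}
\end{lemma}
\begin{proof}
Since $A_1(\alpha)A_{-1}(\alpha)>0$, the discriminant $D(\alpha)$ is not a square in $\C(t)$. So $z_1$ and $\iota_1z_1$ are conjugate over $\C(t)$.

(1) Suppose that $gz_1=z_2$ with $g$ in the group. Then $z_2$ is not rational, and conjugation gives $g\iota_1z_1=\iota_2z_2$. So $\iota_2g\iota_1g^{-1}$ has a fixed point. This is impossible, since it is an odd power of $\iota_2\iota_1$.

(2) The lines $x=\alpha$ and $y=\beta$ contain no base point, so their classes on $\mathcal X$ are $H_1$ and $H_2$. Hence $\theta$ maps the pencil $|H_1|$ to $|H_2|$, and $y\circ\theta$ is a homography of $x$ with constant coefficients. It sends $\alpha$ to $\beta$. It preserves $\{0,\infty\}$, because these values give the only members of the pencils that share a component with the fibre $t=0$.

(3) Conjugation shows in each case that $z_1-\iota_1z_1=2z_1$ is torsion. Conjugation changes the sign of this element and fixes the translation by $2\pi$. So a multiple of $2z_1$ is a period. For small $t$ we have $a_2<\alpha<a_3$. Hence $2z_1=2\pi\nu r$ modulo $i\lambda$, with a constant $r\in\Q\setminus\Z$.

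If $\alpha\neq1$, then $\alpha$ is a branch point for some $t<1$, which forces $r\in\Z$. So $\alpha=1$. As $t\to1$, the ratio of the integrals of $dx/\sqrt D$ over $[a_2,1]$ and $[a_2,a_3]$ tends to $1/2$. Thus $r\in\frac12+\Z$, and the translation $\theta$ by $\pi\nu$ is rational and preserves $\{x=1\}$. As in (2), we get $x\circ\theta=1/x$.

The branch points are thus stable under inversion, so $A_0$ and $A_1A_{-1}$ are invariant under $x\mapsto1/x$. The four roots of $x^2A_1A_{-1}$ in $\mathbb P^1$ differ from $1$, hence form two inverse pairs. Either $A_1$ and $A_{-1}$ are both invariant, and then the group is finite, or $A_{-1}(x)$ is proportional to $A_1(1/x)$. In the latter case zero drift gives equality.

(4) This involution commutes with $\iota_2\iota_1$, so it is a translation. It exchanges the two points of the oval where $x=1$, so it is a real one. It also exchanges the two points where $y=1$.
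\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holo}]
By Proposition~\ref{prop:crit}, it suffices to show that the lowest term of \eqref{eq:exp} after $C_0$ is nonzero.

Two points $z,z'\in\overline\Sigma$ with $\cos z=\cos z'$ satisfy $z'\in\{z,-z,2\pi-z\}$. In type I, $s_1=0$ would thus give $x$ and $y$ a common pole. In the other types, $P_1'\in\{0,\pi\}$ exactly when $P_1$ is fixed by $\iota_1$ or $\iota_2$, that is, in type III. So $s_1\neq0$ in all cases.

The same reasoning, applied to $Z_1$ and $Z_2$, shows that the other factor is nonzero when $\alpha=\beta=0$. In the remaining cases with $e_1=e_2$, Lemma~\ref{lem:lines}(1) gives $\cos w_1\neq\cos w_2$. Finally let $e_1=1$ and $e_2=2$, the opposite case being symmetric. If $\cos w_1=0$, then $2z_1\equiv\pi$. Parts (3) and (4) of that lemma then give $\pi\equiv\pi\nu$, which is false as $\nu$ is nonconstant.
\end{proof}

\subsection{Resonances}
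The bounded torsion elements form the group
\[
\T=2\pi(\Q+\Q\nu)\big/2\pi(\Z+\Z\nu)\simeq(\Q/\Z)^2 .
\]
For coprime integers $p,N$, call $\chi\bigl(2\pi(r+r'\nu)\bigr)=e^{2\pi i(rN+r'p)}$ a \emph{primitive character}. It is the value of $e^{iNz}$ at a \emph{resonance}, that is, a point where $\nu=p/N$. We take $I=(0,q_0)$ so small that $\nu'$ and $c$ do not vanish on it.

\begin{lemma}\label{lem:reson}
Let $\chi$ be a primitive character, and let $\mathcal Z$ be a finite set of bounded elements of $\A$, analytic on $I$. There are distinct resonances $\nu=p/N$, converging to a point of $I$, at which $e^{iNz}=\chi(z)$ for all torsion $z\in\mathcal Z$ and $e^{iNz}\neq\pm1$ for all other $z\in\mathcal Z$.
\end{lemma}
\begin{proof}
The first condition only depends on $(p,N)$ modulo some integer $M$. The coprime pairs of a given class have dense slopes, so we can pick $(p_0,N_0)$ in the right class with $p_0/N_0\in\nu(I)$. Pick $p_1/N_1\in\nu(I)$ with $p_1N_0-p_0N_1=1$, and put
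\[
(p,N)=(p_0,N_0)+kM(p_1,N_1),\qquad k\geq0.
\]
These pairs are coprime. At the corresponding resonances, $Nz/\pi=Ak+B+h(1/k)$, with $h$ holomorphic and zero at $0$.

Suppose that this is an integer for a set of $k$ of positive upper density. Then $A$ and $B$ are real, and $A$ is rational by Weyl's equidistribution theorem. It follows that $B$ is rational and that $h(1/k)=0$ infinitely often. So $h=0$ and $z\in\pi(\Q+\Q\nu)$. Each nontorsion $z$ therefore excludes only a set of $k$ of density zero.
\end{proof}

A list of elements \emph{covers} a set of primitive characters if each of these characters equals $1$ on some torsion element of the list. We use two elementary facts.
\begin{itemize}
\item[(F1)] Every character of a cyclic subgroup of $\T$ extends to a primitive one. Indeed, a change of basis brings the generator to $(1/n,0)$.
\item[(F2)] A list of at most three nonzero elements covers all primitive characters only if it is $\mathcal K=\{\pi,\pi\nu,\pi+\pi\nu\}$. Indeed, an element of order $n>1$ is killed by a proportion $n^{-1}\prod_{l\mid n}(1+1/l)^{-1}$ of them, with $l$ prime. This is at most $1/3$, with equality only for $n=2$.
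\end{itemize}

\subsection{Relations between the zeros and poles}
Write $(X_1,\dots,X_4)=(P_1,P_2,Z_1,Z_2)$. Let $\mathcal M$ be the group of classes of $\sum n_jX_j$, where $n$ runs over $D_4=\{n\in\Z^4:\sum n_j\text{ even}\}$. The exceptional classes of $\mathcal X$ restrict on $E$ to the eight zeros and poles of $x$ and $y$. We can thus label them $E_j^\pm$, with $E_j^\pm$ restricting to a point $\equiv\pm X_j$. It follows that $\mathcal M$ is the quotient of $\Pic^0E$ by the class of $H_2-H_1$.

\begin{lemma}\label{lem:lattice}
The torsion subgroup of $\mathcal M$ is cyclic or equals $\mathcal K\cup\{0\}$. The list $P_1\pm P_2$, $Z_1\pm Z_2$ does not contain $\mathcal K$.
\end{lemma}
\begin{proof}
Write $\mathcal M=D_4/\Gamma$. By the description of $\Pic E$, the lattice $\Gamma$ is generated by the vectors $(m_j^+-m_j^-)_j$, where
\[
C=aH_1+bH_2-\sum_j(m_j^+E_j^++m_j^-E_j^-)
\]
runs over the components of fibres. Such a class has degree $0$ on $E$, and $C^2\geq-2$. Thus $\sum(m_j^++m_j^-)=2a+2b$ and $\sum\bigl((m_j^+)^2+(m_j^-)^2\bigr)\leq2ab+2$. By Cauchy--Schwarz,
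\[
\sum_j(m_j^+-m_j^-)^2\leq4ab+4-(a+b)^2\leq4 .
\]
So $\Gamma$ is generated by vectors of $D_4$ of length at most $2$.

Extend a maximal independent set of these generators to four independent vectors of this kind, spanning a lattice $\Gamma'$. The torsion of $\mathcal M$ is a subquotient of $D_4/\Gamma'$. By Hadamard's inequality this group has order at most $8$. If the order is $8$, the four vectors are orthogonal of length $2$. Their scalar products with $D_4$ are even, so the group has exponent $2$. A subgroup of $\T$ of order at most $7$, or of exponent $2$, is cyclic or equals $\mathcal K\cup\{0\}$.

For the second claim, let $\epsilon_1,\dots,\epsilon_4$ be the vectors $(1,\pm1,0,0)$ and $(0,0,1,\pm1)$. The nonzero vectors of $D_4$ of length at most $2$ are $\pm\epsilon_i$, $\pm\epsilon_i\pm\epsilon_j$ with $i\neq j$, and the \emph{half-sums} $\frac12(\pm\epsilon_1\pm\dots\pm\epsilon_4)$. After renumbering, suppose that $\epsilon_1,\epsilon_2,\epsilon_3$ map onto $\mathcal K$. Then $\Gamma$ has rank at least $3$ and contains $\pm\epsilon_1\pm\epsilon_2\pm\epsilon_3$. It contains no $\epsilon_i$ or $\epsilon_i\pm\epsilon_j$ with distinct $i,j\leq3$.

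If $\epsilon_4\notin\Gamma$, then $\Gamma$ contains no half-sum, as one sees by doubling. So $\Gamma$ is generated by vectors $\epsilon_i\pm\epsilon_4$, and by parity cannot contain $\epsilon_1+\epsilon_2+\epsilon_3$. If $\epsilon_4\in\Gamma$, then $\Gamma$ contains no $\epsilon_i\pm\epsilon_4$ with $i\leq3$, and any two half-sums in $\Gamma$ agree up to sign modulo $\epsilon_4$. So its rank is at most $2$. Both cases are contradictory.
\end{proof}

\begin{lemma}\label{lem:central}
Suppose that $S(x,y)=S(1/x,1/y)$, that $0\notin\cS$, and that $\cS$ covers the primitive characters with $\chi(\pi\nu)=1$. Then $\pi\nu\in\cS$. Moreover, either the type is {\rm I} and $S\in\mathcal A$, or the type is {\rm II} and $S\in\mathcal C$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:lines}(4), $Z_j\equiv\pm P_j+\pi\nu$, so $\pi\nu\in\mathcal M$. By Lemma~\ref{lem:lattice} and (F1), some primitive character has kernel $\{0,\pi\nu\}$ on the torsion of $\mathcal M$. Hence $\pi\nu\in\cS$. In type I this gives $P_1\equiv\pm Z_2$, and Lemma~\ref{lem:corners} yields $S\in\mathcal A$.

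In type II we have $2P_1\equiv\pi\nu$ and
\[
S=d_{0,0}+a(x+1/x)+b(y+1/y)+d(x/y+y/x),
\]
with $ab\neq0$, and $d\neq0$ since the group is infinite. Now $\mathcal M$ is finite, so $\Pic E$ has rank $2$ and $\sum_t(m_t-1)=7$. The fibre $t=0$ has six components: four lines, and one curve above each of $(0,0)$ and $(\infty,\infty)$. So the other fibres contribute $2$.

Their components correspond to the irreducible factors of the Laurent polynomial $S-1/t$, whose Newton polygon is a hexagon with primitive edges. A factorization either consists of two triangles or has a factor supported on a segment. The first kind is determined by the edges, so it occurs for at most one $t$ and contributes at most $1$. The second kind must therefore occur. Then two opposite edge polynomials have a common root, which means $d=a$, $d=b$ or $a=b$.

If $a=b$, the exchange of $x$ and $y$ fixes $P_1$ and conjugates $\iota_1$ to $\iota_2$. So $4P_1=2\pi$ modulo the periods, contradicting $2P_1\equiv\pi\nu$. Hence $S\in\mathcal C$.
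\end{proof}

\subsection{Necessity in Theorem~\ref{thm:main}}
Assume that $F$ is D-algebraic and that $xy$ does not decouple, so that $0\notin\cS$. In our normalization we must show the following: $1/(xy)$ decouples if $\alpha=\beta=0$; $S(\alpha x,\beta y)\in\mathcal A\cup\mathcal B\cup\mathcal C$ if $\alpha\beta>0$; and $\alpha=1$, $S\in\mathcal C$ if $\alpha>0=\beta$.

At a resonance $\nu=p/N$, the denominator $\sin\pi m\nu$ vanishes exactly when $N\mid m$. By \eqref{eq:sm}, $s_N$ vanishes there exactly when $e^{iNz}=1$ for some $z\in\cS$.

Suppose first that $e_1=e_2=e$. Put $\cT=\{w_1+w_2,w_1-w_2\}$. In the degenerate case, put $\cT=\{2Z_1\}$ if $j=1$ and $\cT=\varnothing$ if $j=2$. Only divisors $m$ of $N$ contribute to $C_{eN}$. So $C_{eN}$ has a pole at the resonance unless $e^{iNz}=1$ for some $z\in\cS\cup\cT$. By Proposition~\ref{prop:crit} and Lemma~\ref{lem:reson},
\begin{equation}\label{eq:cover}
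\cS\cup\cT\text{ covers all primitive characters.}
\end{equation}

\subsubsection*{Case 1: $\alpha=\beta=0$}
By Lemma~\ref{lem:lattice} and (F1), some primitive character kills no nonzero torsion element of $\cS\cup\cT$. So $0\in\cT$. But $\cT$ is the list $\cS$ of the reversed model. Hence $1/(xy)$ decouples.

\subsubsection*{Case 2: $e_1=e_2$, $\alpha>0$ and $z_1$ is torsion}
By Lemma~\ref{lem:lines}, we have $\alpha=\beta=1$, $S(x,y)=S(1/x,1/y)$ and $\cT=\{\pi,\pi+\pi\nu\}$. A primitive character with $\chi(\pi\nu)=1$ has $\chi(\pi)=-1$, so it kills no element of $\cT$. Lemma~\ref{lem:central} gives $S\in\mathcal A\cup\mathcal C$.

\subsubsection*{Case 3: $e_1=e_2$, $\alpha>0$ and $z_1$ is not torsion}
At most one element of $\cT$ is torsion, and it is nonzero by Lemma~\ref{lem:lines}(1). Replacing $z_2$ by $2\pi-z_2$ if necessary, \eqref{eq:cover} and (F2) show that the type is I and that
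\[
\{P_1+P_2,\ P_1-P_2,\ z_1+z_2\}=\mathcal K .
\]
Then $z_1+z_2\equiv2P_1$. So the translations by the elements of $\mathcal K$ are rational, and so is the involution $\theta(\omega)=z_1+z_2-\omega$. In particular $z_2$ is not rational, and $\beta>0$. By Lemma~\ref{lem:lines}(2), $\theta$ is $(\alpha y/\beta,\beta x/\alpha)$ or $(\alpha\beta/y,\alpha\beta/x)$.

In the first case $\theta(P_1)$ is a pole of $y$. Then $z_1+z_2\equiv P_1\pm P_2$, which is false. So $S(\alpha x,\beta y)$ has the symmetry that defines $\mathcal B$, and $\theta(P_1)\equiv P_1$ is a zero of $y$. As $d_{1,1}$ and $d_{-1,-1}$ are nonzero, Lemma~\ref{lem:corners} gives $d_{1,-1}d_{-1,1}=0$.

Suppose that only one of these two weights vanishes, say $d_{1,-1}$. Then $d_{1,0}d_{0,-1}\neq0$, by the symmetry and nonsingularity. As $t\to0$,
\[
a_1,a_2=\bigl(d_{-1,0}\mp2\sqrt{d_{-1,1}d_{-1,-1}}\bigr)t+\cdots,\qquad a_3,a_4=\frac1{d_{1,0}t}\mp\frac{c'}{\sqrt t}+\cdots,
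\]
where $c'\neq0$ and $a_1,a_2$ are power series in $t$. The monodromy at $0$ thus exchanges $a_3,a_4$ and fixes $a_1,a_2$. But the rational translation by $\pi\nu$ pairs $a_1$ with $a_4$ and $a_2$ with $a_3$, and the monodromy must preserve this pairing. So both weights vanish, and $S(\alpha x,\beta y)\in\mathcal B$.

\subsubsection*{Case 4: $\alpha=1$ and $\beta\neq1$}
Now $C_N$ has a pole at $\nu=p/N$ unless $s_N\cos Nw_1$ vanishes there. The cosine vanishes exactly when $e^{2iNw_1}=-1$. By (F2), some primitive character $\chi_0$ kills no torsion element of $\cS$. If $w_1$ were not torsion, Lemma~\ref{lem:reson} applied to $\chi_0$ would contradict Proposition~\ref{prop:crit}.

So $S(x,y)=S(1/x,1/y)$ and $2w_1\equiv\pi\nu$, by Lemma~\ref{lem:lines}. The same argument then shows that $\cS$ covers the characters with $\chi(\pi\nu)=1$. Thus Lemma~\ref{lem:central} applies, and $\pi\nu\in\cS$.

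It follows that $s_{2N}$ vanishes at every resonance $p/N$. The only terms of $C_{2N}$ with $N\mid m$ are
\[
-\frac{2s_{2N}\cos2Nw_1}{\sin2\pi N\nu}\qquad\text{and}\qquad\frac{2s_N\cos Nw_2}{\sin\pi N\nu}.
\]
So $C_{2N}$ has a pole unless $s_N\cos Nw_2$ vanishes. Using $\chi_0$ again, we see that $w_2$ is torsion and $\chi_0(2w_2)=-1$. Since $\beta\neq1$, Lemma~\ref{lem:lines}(3), with $x$ and $y$ exchanged, forces $\beta=0$. Then $2w_2\equiv\pm2P_2$.

In type I the second element of $\cS$ is $\pi\nu\pm2P_2$. As $\chi_0(\pi\nu)=-1$, it would be killed by $\chi_0$. Hence the type is II and $S\in\mathcal C$.

Up to exchanging $x$ and $y$, these four cases are exhaustive.\qed

\section{The differentially algebraic cases}\label{sec:suff}

We prove sufficiency in Theorem~\ref{thm:main}. Write $u\approx v$ if $u-v$ is a D-algebraic function of $t$. The value of a function of $\omega$ at one of its poles means the constant term of its Laurent series. Put $f=xy$. By \eqref{eq:RR},
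\begin{equation}\label{eq:shift}
R_x(\omega+2\pi)-R_x(\omega)=f(\omega+2\pi)-f(-\omega).
\end{equation}
So the poles of $R_x$ and $R_y$ lie above points of $E$, and their principal parts are finite sums of those of $f(\pm\omega)$.

Periods and lifts of points of $E$ are D-algebraic in $t$, by the Picard--Fuchs equations. The Weierstrass function $\zeta$ is D-algebraic in its argument and its periods \cite{FS}, and D-algebraicity is preserved by composition \cite{BBMR}. Let $J$ have periods $i\lambda$ and $2\pi$, poles above points of $E$, and D-algebraic principal parts. Then $J$ is a constant plus a combination of translates of $\zeta$ and its derivatives. Hence, for lifts $z,z'$ of points of $E$,
\begin{equation}\label{eq:inv}
J(z)\approx J(z')\qquad\text{and}\qquad J^{(k)}(z)\approx0\quad(k\geq1).
\end{equation}
This applies to the odd function $R_x(\omega+\pi\nu)-R_x(\omega-\pi\nu)$, with $z'=0$. Together with \eqref{eq:shift}, it shows that
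\begin{equation}\label{eq:orbit}
R_x(z)\approx R_x(z')\quad\text{whenever }z\equiv\pm z'.
\end{equation}
Note also that $F\approx R_x(z_1)-R_x(z_2)$ outside the degenerate case.

\subsubsection*{Decoupled models}
If $f=f_1(x)+f_2(y)$, then \eqref{eq:inv} applies to $J=R_x-f_1(x)$, and $F\approx0$. If $1/f$ decouples, apply this to the reversed model, which has the same series $Q(0,0;t)$.

\subsubsection*{The families $\mathcal A$ and $\mathcal C$}
Here $f(\omega+\pi\nu)=1/f(\omega)$. We claim that $f+1/f$ decouples. In $\mathcal A$ this is the equation $S=1/t$, since $d_{1,1}\neq0$ when the group is infinite.

In $\mathcal C$, say $d_{1,-1}=d_{1,0}$. The type is II, because $d_{0,1}=0$ gives the Gouyou-Beauchamps model, whose group is finite \cite{BMM}. The involutions $\iota_1,\iota_2,\iota_1$ successively send $(\infty,\infty)$ to $(\infty,-1)$, $(0,-1)$ and $(0,0)$. So $P_1+\pi\nu\equiv-P_1$. Then
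\[
L_{f+1/f}(g)=c\,\bigl(g'(P_1)+g'(P_1+\pi\nu)\bigr)=0
\]
for every invariant family $g$, and Lemma~\ref{lem:dec} proves the claim.

Write $f+1/f=f_1(x)+f_2(y)$. By \eqref{eq:shift}, the function
\[
J(\omega)=R_x(\omega)+R_x(\omega+\pi\nu)-f_1(x(\omega))
\]
is $2\pi$-periodic. If $2z\equiv\pi\nu$, then $J(z)\approx2R_x(z)$ by \eqref{eq:orbit}. So \eqref{eq:inv} gives $R_x(z)\approx R_x(z')$ for any two such points. The points where $x=1$ or $y=1$ are of this kind. In $\mathcal C$, so are $Z_1$ and $Z_2$. Thus $Q(1,1;t)$ is D-algebraic in both families, and $Q(1,0;t)$ and $Q(0,1;t)$ are D-algebraic in $\mathcal C$.

\subsubsection*{The family $\mathcal B$}
Let $S(\alpha x,\beta y)\in\mathcal B$. The involution $\theta=(\alpha\beta/y,\alpha\beta/x)$ conjugates $\iota_1$ to $\iota_2$. So $\theta(\omega)=\gamma-\omega$ with $2\gamma=2\pi$ modulo the periods, and $z_2\equiv\pm(\gamma-z_1)$. The equation $S=1/t$ gives $f+f\circ\theta=f_1(x)+f_2(y)$.

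The function $R_y(\gamma-\omega)$ satisfies \eqref{eq:shift} with $f\circ\theta$ in place of $f$. Hence
\[
J(\omega)=R_x(\omega)+R_y(\gamma-\omega)-f_1(x(\omega))
\]
is $2\pi$-periodic, and $F\approx J(z_1)\approx J(\gamma/2)\approx0$. This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{ex}\label{ex}
Let $S=2(x+1/x)+xy+1/(xy)$, which lies in $\mathcal A$. The Jacobian matrix of $\iota_2\iota_1$ at its fixed point $(1,1)$ has trace $-2/3$, so the group is infinite. The pole $P_2=(0,\infty)$ is fixed by $\iota_2$ and is a zero of $x$. Hence $P_1\pm P_2\equiv\pi\nu\not\equiv0$, and $xy$ does not decouple. By symmetry, neither does $1/(xy)$. Thus $Q(x,y;t)$, $Q(0,0;t)$, $Q(1,0;t)$ and $Q(0,1;t)$ are D-transcendental, while $Q(1,1;t)$ is D-algebraic and nonholonomic.
\end{ex}

\section{Singular walks}\label{sec:sing}

For singular models there is no period $2\pi\nu$, and hence no small divisor. We use the Stokes phenomenon instead. The operations of Section~\ref{sec:red}, including \eqref{eq:diag}, allow us to assume that $d_{0,0}=0$, $d_{1,-1}=d_{-1,1}=1$ and $d_{1,0}+d_{0,1}>0$.

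\subsection{A formula for the series}
Put $1/t=2\cosh h$. The curve is a conic in $(1/x,1/y)$. It is parametrized by
\[
\frac1x=u_1-\rho\cosh\frac{h\omega}\pi,\qquad\frac1y=u_2-\rho\cosh\frac{h(\omega-\pi)}\pi,
\]
where
\begin{gather*}
u_1=\frac{d_{0,1}+d_{1,0}\cosh h}{2\sinh^2h},\qquad u_2=\frac{d_{1,0}+d_{0,1}\cosh h}{2\sinh^2h},\\
\rho=\frac{\sqrt{d_{1,0}^2+d_{0,1}^2+2d_{1,0}d_{0,1}\cosh h+4d_{1,1}\sinh^2h}}{2\sinh^2h}.
\end{gather*}
The period is $i\lambda$ with $\lambda=2\pi^2/h$, and the involutions are again $-\omega$ and $2\pi-\omega$. The functions $u_j-\rho$ and $h^2\rho$ are even and holomorphic at $h=0$, and the latter is nonzero there. So a point where $x$ or $y$ takes a constant value in $(0,\infty]$ has a lift that is holomorphic at $h=0$. We use these lifts for small $h$.

Let $f=xy$ and $b(\omega)=f(-\omega)-f(\omega+2\pi)$. Both $x$ and $y$ tend to $0$ as $\re\omega\to\pm\infty$. So \eqref{eq:fe} gives \eqref{eq:shift} for large $\re\omega$, and
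\[
R_x(\omega)=\sum_{k\geq0}b(\omega+2\pi k).
\]
This sum is meromorphic for $\omega\in\C$ and $\re h>0$. Up to an algebraic function, $K(\alpha,\beta)Q(\alpha,\beta;t)$ therefore continues to $F=R_x(z_2)-R_x(z_1)$. Here and below, terms involving $z_1$ (resp.\ $z_2$) are omitted if $\alpha=0$ (resp.\ $\beta=0$). Shifting $z_1,z_2$ by multiples of $2\pi$ changes $F$ by an algebraic function, so we may assume that their real parts are large.

Let $B(\xi)=\sum\Res b(\omega)e^{\xi\omega}d\omega$, summed over the lifts just chosen. Then $B(0)=0$. With $\delta=h/\pi$, the Fourier series of $b$ to the right of its poles is $\delta\sum_{n\geq1}B(n\delta)e^{-n\delta\omega}$. Hence
\[
F=\delta\sum_{n\geq1}\Phi(n\delta),\qquad\Phi(\xi)=B(\xi)\,\frac{e^{-\xi z_2}-e^{-\xi z_1}}{1-e^{-2\pi\xi}}.
\]
Up to a power of $h$, the function $\Phi$ is holomorphic in $h$ near $0$. It decays exponentially in a sector around $\R_{>0}$. Let $\mathcal O$ be the field of convergent Laurent series in $h$. By the Euler--Maclaurin formula, the asymptotic expansion of $F$ in a small sector is an element of $\mathcal O$ plus
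\[
\widehat G=-\sum_{k\geq1}\frac{\mathsf B_{2k}}{(2k)!}\,\delta^{2k}\,\Phi^{(2k-1)}(0)\in\C((h)),
\]
where the $\mathsf B_{2k}$ are Bernoulli numbers. It suffices to show that $\widehat G$ is D-transcendental over $\mathcal O$.

\subsection{The Stokes jump}
The poles of $\Phi$ lie in $i\Z$. By Watson's lemma for Laplace integrals,
\[
\int_0^{\infty e^{i\vartheta}}\frac{\Phi(\xi)-\Phi(-\xi)}{e^{-i\lambda\xi}-1}\,d\xi
\]
has expansion $\widehat G$ as $h\to0$ with $\vartheta-\pi<\arg h<\vartheta$. Letting $\vartheta$ vary in $(-\frac\pi2,\frac\pi2)$ and in $(\frac\pi2,\frac{3\pi}2)$ defines two functions $G_+$ and $G_-$. Their sectors have opening larger than $\pi$ and cover a punctured disc. On the overlaps, $G_+-G_-$ is a sum of residues and is $O(e^{-c/|h|})$.

By the Ramis--Sibuya theorem, both expansions are Gevrey of order $1$. On a sector of opening larger than $\pi$, such an expansion determines the function; see \cite{LR} for both results. So a differential polynomial over $\mathcal O$ that vanishes at $\widehat G$ also vanishes at $G_+$ and $G_-$.

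We have $B(im)=-2s_m$, where $s_m=\sum\Res f\cos m\omega\,d\omega$. The proof of Lemma~\ref{lem:res} still applies, so $s_m$ is given by \eqref{eq:sm} with $P_j$ in place of $P'_j$. For $h>0$ and $W=e^{-\lambda}$, the residue theorem gives
\[
G_+-G_-=\sum_{m\geq1}\frac{\varepsilon_m}{e^{m\lambda}-1}=\sum_{N\geq1}C_NW^N=:\Delta,
\]
where
\[
\varepsilon_m=-4i\,s_m\,(\cos mz_2-\cos mz_1),\qquad C_N=\sum_{m\mid N}\varepsilon_m\in\mathcal O .
\]

\begin{lemma}\label{lem:many}
Infinitely many $C_N$ are nonzero.
\end{lemma}
\begin{proof}
We first show that $\varepsilon_1\neq0$. We have $\cosh(hP_1/\pi)=u_1/\rho$ and $\cosh(h(P_2-\pi)/\pi)=u_2/\rho$. Continue these identities to $h\to+\infty$.
\begin{itemize}
\item In type I both right sides stay bounded, which excludes $P_2\in\pm P_1+2\pi\Z$.
\item In type II, $u_1/\rho$ grows like $e^{h/2}$, which excludes $P_1\in\pi\Z$.
\item In type III, $P_1\in\{0,\pi\}$.
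\end{itemize}
So $s_1\neq0$. If $\alpha\beta>0$, the proof of Lemma~\ref{lem:lines}(1) gives $\cos z_1\neq\cos z_2$. If, say, $\beta=0$, then $\cosh(hz_1/\pi)=(u_1-1/\alpha)/\rho$ is negative for large $h$. So $z_1$ is not a real constant, and $\cos z_1\neq0$.

Suppose that $C_N=0$ for large $N$, and fix $h$ with $\varepsilon_1\neq0$. By M\"obius inversion, $\varepsilon_m$ takes finitely many values. Being an exponential polynomial in $m$, it is periodic. For a large prime $l$ congruent to $1$ modulo the period, we get $C_l=2\varepsilon_1\neq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Let $\mathfrak p$ be the ideal of differential polynomials over $\mathcal O$ that vanish at $\widehat G$. For $P\in\mathfrak p$, expand $P(g+\Delta)=\sum_NP_N(g)W^N$, where $g$ is an indeterminate. Then $\sum_NP_N(G_-)W^N=P(G_+)=0$ for small $h>0$. If $P_0,\dots,P_{N-1}\in\mathfrak p$, they vanish at $G_-$. So $P_N(G_-)$ is exponentially small, and $P_N\in\mathfrak p$.

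The substitution $g\mapsto g+\Delta$ thus preserves $\mathfrak p[[W]]$. Iterating it, $P(\widehat G+n\Delta)=0$ in $\C((h))[[W]]$ for all integers $n\geq0$. Each coefficient of $W^N$ is a polynomial in $n$, so its linear term vanishes. This says that the linearization of $P$ at $\widehat G$ kills every $C_NW^N$.

If $\mathfrak p\neq0$, choose $P$ of least order and degree. Its linearization is then a nonzero operator. By Lemma~\ref{lem:many}, it has infinitely many linearly independent solutions in the differential field $\C((h))((W))$, whose constants are $\C$. This is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A nonsingular unweighted model that lies in $\mathcal A$ or $\mathcal B$, or in $\mathcal C$ after rescaling one variable, is centrally symmetric. All such models have a finite group \cite{BMM}. So only decoupling matters. Up to exchanging $x$ and $y$, the decoupled unweighted models with infinite group are \cite{BBMR,DHRS,HS}
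\begin{gather*}
\mathrm{\{N,E,S,SW\},\ \{N,S,W,NE\},\ \{N,E,W,NE,SW\},\ \{N,S,W,NE,SW\},}\\
\mathrm{\{N,E,SE,SW\},\ \{N,E,W,SE\},\ \{N,E,S,SE,SW\},}\\
\mathrm{\{N,E,S,W,NE\},\ \{N,E,S,NW,SE\}.}
\end{gather*}
Reversal permutes the first four, and sends the last five to five models outside the list. Theorems~\ref{thm:holo}, \ref{thm:main} and~\ref{thm:sing} give the result.
\end{proof}

\end{document}
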